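\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
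\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Endomorphism algebras in positive characteristic]
{Endomorphism algebras of simple abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $D$ be a division algebra over $\Q$ with a positive involution.
We determine all $g$ for which $D$ is the endomorphism algebra of a $g$-dimensional abelian variety over $k$.
This solves a problem of Mumford and Oort, the counterpart of the classification of Albert and Shimura in characteristic zero.
We also determine the Newton polygons of these abelian varieties.
A Newton polygon with $D$-structure comes from an abelian variety with $D$-action exactly when an abelianized obstruction in the Brauer group of the center of $D$ vanishes.
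Monodromy along a Hecke orbit then decides whether the endomorphism algebra can be made equal to $D$.
There is no restriction on $p$ or on the ramification of $D$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $p$ be a prime, let $\F$ be an algebraic closure of $\F_p$, and let $k\supseteq\F$ be an algebraically closed field.
If $A$ is a simple abelian variety over $k$, then $\End^0(A)\coloneqq\End(A)\otimes\Q$ is an \emph{Albert algebra}, that is, a finite-dimensional division algebra over $\Q$ admitting a positive involution.

Let $D$ be an Albert algebra with center $K$, and write $[D:K]=d^2$.
A bar denotes complex conjugation.
By \cite[Section~21]{Mum70}, $D$ is of one of the following types.
\begin{itemize}
\item[(I)] $K$ is totally real and $D=K$.
\item[(II)] $K$ is totally real and $D$ is a totally indefinite quaternion algebra.
\item[(III)] $K$ is totally real and $D$ is a totally definite quaternion algebra.
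\item[(IV)] $K$ is a CM field, $\inv_vD+\inv_{\bar v}D=0$ for every place $v$, and $\inv_vD=0$ if $v=\bar v$.
\end{itemize}
We consider the problem of finding all pairs $(D,g)$ such that $D\simeq\End^0(A)$ for some abelian variety $A$ of dimension $g$ over $k$.

In characteristic zero the corresponding problem was solved by Albert and Shimura \cite{Shi63}.
For $k=\F$ it is solved by the theorems of Tate and Honda \cite{Tat66,Hon68,Tat69}.
For larger $k$ it goes back to Mumford \cite[Section~21]{Mum70}, who gives necessary conditions.
In terms of
\begin{equation}\label{e:rank}
n\coloneqq\frac{2g}{d\,[K:\Q]},
\end{equation}
these say that $n$ is an integer, and that it is even in types (I) and (II).
In characteristic zero $n$ must also be divisible by $d$, because $D$ acts on rational homology.
Gerritzen \cite{Ger71} and Oort--van der Put \cite{OP88} use non-Archimedean uniformization to realize a given Albert algebra in suitable dimensions.
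Oort studies the problem in \cite{Oor88}, where he finds further restrictions and examples, especially in prime dimension.
These works already show that type (III) can occur in odd dimension greater than one.
We know of no earlier answer covering all $D$ and $g$.

For a place $v\mid p$ of $K$, set $h_v\coloneqq[K_v:\Q_p]$, and let $a_v\in[0,1)$ represent $\inv_vD$.
Let $D_{p,\infty}$ be the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$.

\begin{theorem}[Theorems~\ref{thm:real} and~\ref{thm:cm}]\label{thm:main}
Suppose that $k\neq\F$, and let $g\geq1$.
There is an abelian variety $A$ of dimension $g$ over $k$ with $\End^0(A)\simeq D$ if and only if $n$ is an integer,
\begin{equation}\label{e:away}
n\cdot\inv_vD=0\qquad\text{for every finite place }v\nmid p\text{ of }K,
\end{equation}
and the condition below for the type of $D$ holds.
\begin{itemize}
\item[(I)] The integer $n$ is even.
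\item[(II)] The integer $n$ is even. If $n=2$, some $v\mid p$ satisfies $h_v>1$ or $a_v=0$.
\item[(III)] One of the following holds:
\begin{itemize}
\item $n\geq4$ is even;
\item $n\geq5$ is odd and $D\simeq D_{p,\infty}\otimes K$;
\item $n=3$, $D\simeq D_{p,\infty}\otimes K$, and $p$ does not split completely in $K$;
\item $n=1$ and $D\simeq D_{p,\infty}$.
\end{itemize}
\item[(IV)] One of the following holds:
\begin{itemize}
\item $n\geq3$;
\item $n=2$, and none of the following three statements is true:
\begin{itemize}
\item[(a)] $v=\bar v$ for every $v\mid p$,
\item[(b)] $h_v=1$ and $a_v\neq0$ for every $v\mid p$,
\item[(c)] the only places above $p$ are two conjugate places $v\neq\bar v$, and $(h_v,a_v)$ is $(1,0)$ or $(2,\frac12)$;
\end{itemize}
\item $n=1$, and there are $s_v\in\Q\cap[0,1]$, for $v\mid p$, with $s_v+s_{\bar v}=1$ and $h_vs_v-a_v\in\Z$, such that $v\mapsto s_v$ does not factor through the places of a proper subfield of $K$.
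\end{itemize}
\end{itemize}
For $k=\F$, exactly the cases with $n=1$ occur.
\end{theorem}

The cases with $n=1$ restate Honda--Tate theory, and there are only finitely many families $(s_v)$ to test.
The content of the theorem lies in $n\geq2$.
When $d\nmid n$, the action of $D$ cannot be lifted to characteristic zero, so these cases cannot be obtained by reduction from the classification there.

We prove a finer statement, in which the slopes are prescribed.
A \emph{Newton datum of rank $n\geq1$ for $D$} is a family $\nu=(m_v(s))$ of nonnegative integers, indexed by the places $v\mid p$ of $K$ and by $s\in\Q\cap[0,1]$, such that
\begin{equation}\label{e:newton}
\sum_sm_v(s)=n,\qquad m_{\bar v}(1-s)=m_v(s),\qquad m_v(s)\,(h_vs-a_v)\in\Z.
\end{equation}
We call $m_v(s)$ the multiplicity of the slope $s$ at $v$, and we set $t_v(\nu)\coloneqq\sum_sm_v(s)s$.
An abelian variety $A$ with an action of $D$ has a Newton datum $\cN(A)$, defined in Section~\ref{ss:newton} from its $p$-divisible group.

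Our description of the image of $\cN$ resembles a result in Kang's work on the central algebraic cohomology $H^1(\mathcal E,Z\to G)$ of a Galois gerbe $\mathcal E$.
By \cite[Proposition~2.14]{Kan26}, a central Newton homomorphism over a number field is realized by a cohomology class exactly when an obstruction in the abelian cohomology group $H^2_{\mathrm{ab}}$ of $G$ vanishes.
For $G=\GL_n$ over $K$, the determinant identifies this group with $\Br(K)$.
We need the analogous criterion twisted by the class $[D]$, and for Newton data which are not central.

Let $c(\nu)\in\Br(K)$ be the class with invariants
\begin{equation}\label{e:c}
\inv_vc(\nu)=
\begin{cases}
h_v\,t_v(\nu)&\text{if }v\mid p,\\
n/2&\text{if $v$ is real},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
This class exists because $\sum_{v\mid p}h_vt_v(\nu)=n[K:\Q]/2$.
We define the \emph{abelianized obstruction} by
\[
\delta_D(\nu)\coloneqq n[D]-c(\nu)\in\Br(K).
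\]

\begin{theorem}[Theorem~\ref{thm:image}]\label{thm:intro-image}
A Newton datum $\nu$ for $D$ comes from an abelian variety over $k$ with an action of $D$ if and only if $\delta_D(\nu)=0$.
\end{theorem}

The proof passes to a maximal torus, where the Newton datum becomes central.
For a torus, Honda--Tate theory produces the abelian variety directly.
This parallels the obstruction principle of \cite{Kan26}, as explained in Remark~\ref{rmk:gerbe}, but our proofs do not depend on its theorems.
Related constructions over finite fields appear in \cite{LO74} and \cite[Section~10]{Kot92}.

It remains to decide when the action of $D$ can account for all endomorphisms.
For a subfield $K'\subseteq K$, call $\nu$ \emph{$K'$-basic} if, for each place $v'\mid p$ of $K'$, one and the same slope is the only slope at all places $v\mid v'$.
We say \emph{basic} for $K$-basic.
A datum of rank one is \emph{primitive} if it is not $K'$-basic for any proper subfield $K'$.
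A datum is \emph{balanced} if $t_v(\nu)=n/2$ for every $v\mid p$.

\begin{theorem}[Theorem~\ref{thm:slopes}]\label{thm:intro-slopes}
Suppose that $k\neq\F$, and let $\nu$ be a Newton datum of rank $n$ for $D$.
There is an abelian variety $A$ over $k$ with an isomorphism $D\simeq\End^0(A)$ for which $\cN(A)=\nu$ if and only if $\delta_D(\nu)=0$ and one of the following holds.
\begin{enumerate}
\item $n=1$ and $\nu$ is primitive.
\item $n=2$, $\nu$ is not basic, and $D$ is of type \textup{(I)} or \textup{(II)}.
\item $n=2$, $\nu$ is neither basic nor balanced, and $D$ is of type \textup{(IV)}.
\item $n\geq3$ and $\nu$ is not basic.
\end{enumerate}
For $k=\F$, the same holds with only case \textup{(1)} allowed.
\end{theorem}

For existence we move the abelian variety of Theorem~\ref{thm:intro-image} in the Zariski closure of its $\ell$-power Hecke orbit.
The method for computing monodromy on such a closure is due to Chai \cite{Cha95,Cha05}.
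The moduli spaces needed here may have no points in characteristic zero and may be arbitrarily ramified at $p$, so we give the argument in full.

Section~\ref{s:obstruction} constructs the Newton map and identifies its image.
Section~\ref{s:monodromy} relates slopes, monodromy, and endomorphisms, and proves Theorem~\ref{thm:intro-slopes}.
Section~\ref{s:explicit} specializes that theorem to the four types and gives examples.

\section{The Newton map and the abelianized obstruction}\label{s:obstruction}

We fix a positive involution $*$ of $D$.
We also fix, for the rest of the paper, a prime $\ell\neq p$ which splits completely in $K$ and above which $D$ is split.

\subsection{Abelian varieties with an algebra action}\label{ss:prelim}

For a semisimple $\Q$-algebra $B$, a \emph{$B$-variety} is a nonzero abelian variety $A$ with a unital homomorphism $\iota\colon B\to\End^0(A)$.
The \emph{rank} of a $D$-variety of dimension $g$ is the number \eqref{e:rank}.
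The \emph{slope} of an isoclinic $p$-divisible group is its dimension divided by its height.
We use the following known facts.

\begin{itemize}
\item[(F1)] An endomorphism has the same characteristic polynomial, with rational coefficients, on every Tate module and on the Dieudonn\'e module; see \cite[Section~19]{Mum70} and \cite[Chapter~V]{Dem72}.
Consequently, let $A$ be an $L$-variety for a number field $L$, and set $r\coloneqq2\dim A/[L:\Q]$.
Then $V_{\ell'}A$ is free of rank $r$ over $L\otimes\Q_{\ell'}$ for every prime $\ell'\neq p$.
Also $A[p^\infty]$ is isogenous to a product $\prod_{u\mid p}A[u^\infty]$, where $A[u^\infty]$ has height $r[L_u:\Q_p]$.

\item[(F2)] Over $k$, the endomorphism algebra of an isoclinic $p$-divisible group of slope $s$ and height $H$ is central simple over $\Q_p$, of degree $H$ and invariant $s$.
If the $L$-variety $A$ is defined over $\F_q$ and its Frobenius endomorphism $\pi$ lies in $L$, then $A[u^\infty]$ is isoclinic of slope $\ord_u\pi/\ord_uq$; see \cite[Chapters~IV--V]{Dem72}.

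\item[(F3)] For every Weil $q$-number $\pi$ there is a simple abelian variety $A_\pi$ over $\F_q$ with Frobenius $\pi$.
Its endomorphism algebra $D_\pi$ over $\F_q$ has center $\Q(\pi)$.
The invariants of $D_\pi$ are $[\Q(\pi)_u:\Q_p]\ord_u\pi/\ord_uq$ at $u\mid p$, $\frac12$ at real places, and $0$ elsewhere.
If $d_\pi$ is the degree of $D_\pi$, then $2\dim A_\pi=d_\pi[\Q(\pi):\Q]$; see \cite[Th\'eor\`eme~1]{Tat69}.

\item[(F4)] Let $A$ and $A'$ be abelian varieties over a field $\kappa$ finitely generated over $\F_p$.
Then $V_\ell A$ is a semisimple Galois module, and $\Hom_\kappa(A,A')\otimes\Q_\ell=\Hom_{\Gal}(V_\ell A,V_\ell A')$.
This is the theorem of Tate, Zarhin, and Mori; see \cite{Tat66}, \cite[Chapitre~XII]{MB85}, and \cite{Zar14}.

\item[(F5)] The Newton polygon of an $F$-crystal on a variety is constant on a dense open subset \cite[Theorem~2.3.1]{Kat79}.
\end{itemize}

\begin{lemma}[{cf.\ \cite[Section~9]{Kot92}}]\label{lem:polarization}
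Let $B$ be a semisimple $\Q$-algebra with a positive involution $*$.
Every $B$-variety over $k$ has a polarization whose Rosati involution sends $\iota(b)$ to $\iota(b^*)$ for all $b\in B$.
\end{lemma}

We call such a polarization \emph{compatible}.

\begin{proof}
Choose any polarization $\mu$, with Rosati involution $\dagger$.
It suffices to find a positive definite element $c=c^\dagger$ of $\End^0(A)$ with $\iota(b)^\dagger c=c\,\iota(b^*)$ for all $b$, since a multiple of $\mu c$ is then a compatible polarization.
These equations are linear over $\Q$ and positivity is an open condition, so a solution in $\End^0(A)\otimes\R$ is enough.
The group $\{u\in B\otimes\R\mid uu^*=1\}$ is compact and spans $B\otimes\R$.
The average of $\iota(u)^\dagger\iota(u)$ over this group is a solution.
\end{proof}

Let $A$ be a $D$-variety of rank $n$ with a compatible polarization, and set $V\coloneqq V_\ell A$.
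For an embedding $\sigma\colon K\to\Q_\ell$, write $D\otimes_{K,\sigma}\Q_\ell=\End(M_\sigma)$ with $\dim M_\sigma=d$.
By (F1) and Morita equivalence,
\begin{equation}\label{e:morita}
V=\bigoplus_\sigma V_\sigma,\qquad V_\sigma=M_\sigma\otimes W_\sigma,\qquad\dim W_\sigma=n.
\end{equation}
In particular, $n$ is an integer.
The involution $*$ is orthogonal in types (I) and (II), symplectic in type (III), and of the second kind in type (IV).
Hence the Weil pairing makes $W_\sigma$ a symplectic space in types (I) and (II) and an orthogonal space in type (III).
In type (IV) it gives a perfect pairing $W_\sigma\times W_{\bar\sigma}\to\Q_\ell(1)$.

Let $G$ be the $\ell$-adic Lie group of $D$-linear isometries of $V$.
According to the type, it is $\prod_\sigma\operatorname{Sp}(W_\sigma)$, $\prod_\sigma\operatorname{O}(W_\sigma)$, or $\prod_{\{\sigma,\bar\sigma\}}\GL(W_\sigma)$.
We write its derived Lie algebra as
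\[
\fg=\prod_{\{\sigma,\bar\sigma\}}\fg_\sigma,\qquad
\fg_\sigma=\mathfrak{sp}(W_\sigma),\quad\mathfrak{so}(W_\sigma),\quad\text{or}\quad\mathfrak{sl}(W_\sigma).
\]
We call the polarized $D$-variety \emph{adapted} if each $\fg_\sigma$ is simple over $\Q_\ell$, contains a nonzero nilpotent element, and acts absolutely irreducibly on $W_\sigma$.
In types (I), (II), and (IV), this holds whenever $n\geq2$.
In type (III), it holds if $n\geq3$, every $W_\sigma$ is isotropic, and every $W_\sigma$ has Witt index one when $n=4$.
In that last case, $\mathfrak{so}(W_\sigma)$ is $\mathfrak{sl}_2$ over a quadratic extension of $\Q_\ell$.

\subsection{The Newton map}\label{ss:newton}

Let $A$ be a $D$-variety of rank $n$ over $k$.
Let $H_v(s)$ be the height of the slope $s$ part of $A[v^\infty]$, and set
\[
m_v(s)\coloneqq\frac{H_v(s)}{d\,h_v},\qquad\cN(A)\coloneqq(m_v(s))_{v,s}.
\]
For any Newton datum $\nu$, the last condition of \eqref{e:newton} shows that $\delta_D(\nu)$ is split above $p$.
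Inspection of the other places gives
\begin{equation}\label{e:vanishing}
\delta_D(\nu)=0\iff\text{\eqref{e:away} holds, and $n$ is even in types (I) and (II).}
\end{equation}

\begin{lemma}\label{lem:newton}
The family $\cN(A)$ is a Newton datum of rank $n$ for $D$, and $\delta_D(\cN(A))=0$.
\end{lemma}

\begin{proof}
The first identity of \eqref{e:newton} follows from (F1).
The second holds because a compatible polarization makes $A[\bar v^\infty]$ isogenous to the dual of $A[v^\infty]$.
Suppose that $H_v(s)>0$.
By (F2), the $K_v$-linear endomorphism algebra of the slope $s$ part is central simple over $K_v$, of degree $H_v(s)/h_v$ and invariant $h_vs$.
The centralizer of $D\otimes_KK_v$ in it has degree $m_v(s)$ and invariant $h_vs-a_v$.
Thus $m_v(s)$ is an integer which kills $h_vs-a_v$ modulo $\Z$.

For a finite place $v\nmid p$, the action on the Tate module embeds $D\otimes_KK_v$ in $M_{nd}(K_v)$.
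Its centralizer has degree $n$ and invariant $-\inv_vD$, which proves \eqref{e:away}.
In types (I) and (II), $n$ is even because $W_\sigma$ is symplectic.
We conclude by \eqref{e:vanishing}.
\end{proof}

\subsection{Central Newton data}

Let $L$ be a CM field or a totally real field.
A \emph{slope function} on $L$ is a family $\mathbf s=(s_u)_{u\mid p}$ in $\Q\cap[0,1]$ with $s_u+s_{\bar u}=1$.
As in \eqref{e:c}, let $c(\mathbf s)\in\Br(L)$ have invariant $[L_u:\Q_p]s_u$ at $u\mid p$, $\frac12$ at real places, and $0$ elsewhere.

\begin{lemma}\label{lem:rank-one}
Let $B$ be a central simple $L$-algebra of degree $d$ with $[B]=c(\mathbf s)$.
There is a $B$-variety $A$ over $\F$ with $2\dim A=d[L:\Q]$ such that each $A[u^\infty]$ is isoclinic of slope $s_u$.
\end{lemma}

\begin{proof}
For sufficiently divisible $N$ there is an algebraic integer $\alpha\in L$, a unit outside $p$, with $\ord_u\alpha=Ns_u\ord_up$ for all $u\mid p$.
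Then $\alpha\bar\alpha=\varepsilon p^N$ for a unit $\varepsilon=\bar\varepsilon$.
So $\pi\coloneqq\alpha^2/\varepsilon$ is a Weil $q$-number for $q=p^{2N}$, and $\ord_u\pi/\ord_uq=s_u$.

Set $L'\coloneqq\Q(\pi)$.
By (F3), we have $[D_\pi\otimes_{L'}L]=c(\mathbf s)=[B]$.
Hence $B\otimes_{L'}D_\pi^{\mathrm{op}}\simeq M_{dd_\pi}(L)$.
The simple module of this algebra is a right $D_\pi$-vector space of dimension $m=d[L:L']/d_\pi$, with a commuting action of $B$.
This gives an $L'$-algebra homomorphism $B\to M_m(D_\pi)$.
Thus $A_\pi^m$ is a $B$-variety of the stated dimension whose Frobenius is $\pi\in L$.
Its slopes are given by (F2).
\end{proof}

\begin{remark}\label{rmk:gerbe}
We explain the relation with \cite{Kan26}.
Let $\mathcal E$ be the pseudomotivic gerbe of \cite{LR87}, with band the Weil-number pro-torus $P$ and class $\xi\in H^2(\Q,P)$.
A slope function defines a homomorphism $P\to\Res_{L/\Q}\mathbb G_m$, which sends $\xi$ to $c(\mathbf s)$, up to a sign convention.
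By \cite[Lemma~2.1]{Kan26}, the hypothesis of Lemma~\ref{lem:rank-one} says that this homomorphism lifts to a morphism from $\mathcal E$ to the gerbe of $B$.

In rank $n$, the map from $H^2$ of the center of $\GL_n$ to $H^2_{\mathrm{ab}}(K,\GL_n)$ is multiplication by $n$ on $\Br(K)$.
For basic $\nu$, the class $c(\nu)$ is therefore the obstruction of \cite[Proposition~2.14]{Kan26}, and $\delta_D(\nu)$ is its twist by $D$.
The next proof lifts the vanishing of this abelianized class to the vanishing of the full obstruction on a maximal torus.
\end{remark}

\subsection{The image of the Newton map}

\begin{theorem}\label{thm:image}
A Newton datum $\nu$ of rank $n$ for $D$ equals $\cN(A)$ for some $D$-variety $A$ over $k$ if and only if $\delta_D(\nu)=0$.
In that case $A$ can be chosen over $\F$.
If moreover $n\geq2$, with $n\geq3$ in type \textup{(III)}, then $A$ and a compatible polarization can be chosen to be adapted.
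\end{theorem}

\begin{proof}
Necessity is Lemma~\ref{lem:newton}.
Suppose that $\delta_D(\nu)=0$.
By weak approximation and Krasner's lemma, \'etale algebras of a common degree at finitely many places of a number field are the completions of a field extension of that degree.
We use this to choose extensions, splitting all real places whenever a totally real field is wanted.

\emph{Suppose first that $K$ is a CM field}, with maximal totally real subfield $K_0$.
Choose a totally real extension $L_0/K_0$ of degree $n$ as follows, where $w$ denotes the place of $K_0$ below $v$.
\begin{enumerate}
\item For $v\mid p$ with $v\neq\bar v$, the algebra $L_0\otimes_{K_0}K_{0,w}$ has one field factor of degree $m_v(s)$ for each slope $s$ occurring at $v$.
\item For $v\mid p$ with $v=\bar v$, it has $m_v(\frac12)$ factors equal to $K_{0,w}$.
For each slope $s<\frac12$ occurring at $v$, it has one more factor, a field extension of $K_v$ of degree $m_v(s)$.
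\item For $v\nmid p$ with $\inv_vD\neq0$, it is a field.
\end{enumerate}
Let $L\coloneqq L_0K$, a CM field of degree $n$ over $K$.
A factor attached to $s$ in (1), or to $s<\frac12$ in (2), gives two conjugate places $u\mid v$ and $\bar u\mid\bar v$ of $L$.
Both have local degree $m_v(s)$ over $K$, and we set $s_u\coloneqq s$ and $s_{\bar u}\coloneqq1-s$.
The remaining places above $p$ are fixed by conjugation and have local degree one over $K$, and we give them slope $\frac12$.

We claim that $[D\otimes_KL]=c(\mathbf s)$.
At $u\mid v\mid p$, the required identity is
\begin{equation}\label{e:local-check}
[L_u:K_v]\,(h_vs_u-a_v)\in\Z.
\end{equation}
For $u\neq\bar u$ it follows from \eqref{e:newton}.
For $u=\bar u$ it holds because $h_v$ is even and $a_v=0$.
At a place $v$ as in (3), we have $v\neq\bar v$, so the local degree is $n$ and \eqref{e:away} applies.
Both classes are split at all other places.
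Lemma~\ref{lem:rank-one} now gives a $(D\otimes_KL)$-variety $A$.
By (F1), it is a $D$-variety of rank $n$ with $\cN(A)=\nu$.
It is adapted if $n\geq2$.

\emph{Suppose next that $K$ is totally real}, and set $r\coloneqq\lfloor n/2\rfloor$.
If $r>0$, choose a totally real extension $L_0/K$ of degree $r$ and then a totally imaginary quadratic extension $L/L_0$, as follows.
\begin{enumerate}
\item Above $v\mid p$, the field $L_0$ has one place of local degree $m_v(s)$ for each slope $s<\frac12$ occurring at $v$, and this place splits in $L$.
It has $\lfloor m_v(\frac12)/2\rfloor$ further places, which have local degree one and are inert in $L$.
\item Every finite $v\nmid p$ with $\inv_vD\neq0$ splits completely in $L_0$, and the places above it are inert in $L$.
\item Every $v\mid\ell$ splits completely in $L_0$.
Exactly one place above it splits in $L$, and the others are inert.
\end{enumerate}
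Assign the slopes $s$ and $1-s$ above the split places in (1), and $\frac12$ above the inert ones.
Then \eqref{e:local-check} holds, by \eqref{e:newton} in the first case and because $2a_v\in\Z$ in the second.
By (2), $D\otimes_KL$ is split outside $p$.
So $[D\otimes_KL]=c(\mathbf s)$, and Lemma~\ref{lem:rank-one} gives a $(D\otimes_KL)$-variety $A'$ of rank $2r$ over $D$.
If $r=0$, set $A'\coloneqq0$.

If $n$ is even, take $A\coloneqq A'$.
If $n$ is odd, then \eqref{e:vanishing} shows that $D$ is of type (III) and is split at all finite $v\nmid p$.
Each $m_v(\frac12)$ is odd, so \eqref{e:newton} gives $a_v\equiv h_v/2\pmod\Z$.
Therefore
\begin{equation}\label{e:odd}
D\simeq D_{p,\infty}\otimes K.
\end{equation}
Lemma~\ref{lem:rank-one}, for the constant slope function $\frac12$ on $K$, gives a $D$-variety $A''$ of rank one.
Take $A\coloneqq A'\times A''$.
In both cases $\cN(A)=\nu$.

It remains to make $A$ adapted in type (III) when $n\geq3$.
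Give $A'$ a polarization compatible with the positive involution $b\otimes x\mapsto b^*\otimes\bar x$ of $D\otimes_KL$, and give $A''$ any compatible polarization.
Then the part of $W_\sigma$ coming from $A'$ is an orthogonal sum of $r$ planes, one for each place of $L_0$ above $\sigma$.
The form on each plane is a multiple of the corresponding local norm form of $L/L_0$.
By (3), one plane is hyperbolic and the others are anisotropic.
Thus $W_\sigma$ is isotropic, and its Witt index is one if $n=4$.
\end{proof}

\section{Monodromy and endomorphisms}\label{s:monodromy}

\subsection{Frobenius and slopes}

Part (1) of the next lemma is the familiar characterization of basic points; compare \cite[Chapter~6]{RZ96}.

\begin{lemma}\label{lem:frobenius}
Let $A$ be a $D$-variety of dimension $g$ and rank $n$ over $\F_q$, with Frobenius $\pi$ and Newton datum $\nu$.
\begin{enumerate}
\item For a subfield $K'\subseteq K$, the datum $\nu$ is $K'$-basic if and only if $\pi^N\in K'$ for some $N\geq1$.
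One may then take $N$ depending only on $g$.
\item The determinant $\beta$ of $\pi$ on the $K\otimes\Q_\ell$-module $V_\ell A$ lies in $K$ and satisfies $\beta\bar\beta=q^{nd}$.
The datum $\nu$ is balanced if and only if $\beta/\bar\beta$ is a root of unity.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\pi$ is central in the semisimple algebra $\End^0_{\F_q}(A)$, the algebras $K'[\pi]$ and $K[\pi]$ are products of number fields.
We apply (F1) and (F2) to the corresponding isogeny factors of $A$.

If $\pi^N\in K'$, then (F2) shows that $\nu$ is $K'$-basic.
Conversely, suppose that $\nu$ is $K'$-basic, and let $\tau_1,\tau_2\colon K'[\pi]\to\bar\Q$ be homomorphisms which agree on $K'$.
By (F2), $\tau_1(\pi)/\tau_2(\pi)$ is a unit above $p$.
It is also a unit at all other finite places and has absolute value one at all infinite places.
Hence it is a root of unity, of degree at most $(2g)^2$ over $\Q$.
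Its order divides an integer $N$ depending only on $g$.
Thus $\tau_1(\pi^N)=\tau_2(\pi^N)$ for all such pairs, and $\pi^N\in K'$.

For (2), write $K[\pi]=\prod_jL_j$, and let $r_j$ be the integer in (F1) for the $j$th factor of $A$.
Then $\beta=\prod_jN_{L_j/K}(\pi)^{r_j}\in K$.
This element is a unit outside $p$, and its complex absolute values are $q^{nd/2}$.
By (F1) and (F2), we have $\ord_v\beta/\ord_vq=d\,t_v(\nu)$ for $v\mid p$.
Since $t_{\bar v}(\nu)=n-t_v(\nu)$, the element $\beta/\bar\beta$ is a unit exactly when $\nu$ is balanced.
Its complex absolute values are all one, so it is a unit exactly when it is a root of unity.
\end{proof}

\begin{proposition}\label{prop:necessary}
Let $A$ be a $D$-variety over $k$ with $\End^0(A)=D$.
Then $\nu\coloneqq\cN(A)$ satisfies one of the conditions \textup{(1)--(4)} of Theorem~\ref{thm:intro-slopes}.
If $k=\F$, it satisfies \textup{(1)}.
\end{proposition}

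\begin{proof}
Choose a finitely generated field $\kappa\subset k$ over which $A$, its endomorphisms, and a compatible polarization are defined.
Spread these out over a smooth variety $S$ over a finite field, with function field $\kappa$.
Applying (F5) to the $v$-parts, we may assume that every fiber has Newton datum $\nu$.
Let $\Pi\subset\GL(V_\ell A)$ be the image of the arithmetic fundamental group of $S$.
By Chebotarev's theorem, the Frobenius elements of the points of $S$ over finite fields are dense in $\Pi$.
By (F4), the $W_\sigma$ are absolutely irreducible and pairwise non-isomorphic as representations of any open subgroup of $\Pi$.
If $k=\F$, then $\Pi$ is commutative, so $n=1$.

Suppose that $\nu$ is $K'$-basic.
By Lemma~\ref{lem:frobenius}(1) and density, $\gamma^N\in K'\otimes\Q_\ell$ for every $\gamma\in\Pi$.
The $N$th powers in the $\ell$-adic Lie group $\Pi$ contain an open subgroup.
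This subgroup acts on $W_\sigma$ by a character depending only on $\sigma|_{K'}$.
Hence $n=1$ and $K'=K$.
So $\nu$ is primitive if $n=1$, and is not basic if $n\geq2$.

Now let $n=2$.
In type (III), $\Pi$ acts by similitudes on the orthogonal plane $W_\sigma$.
A subgroup of index at most two preserves each isotropic line over $\bar\Q_\ell$, which contradicts absolute irreducibility.

In type (IV), let $\chi$ be the cyclotomic character and set $\chi_\sigma\coloneqq\det W_\sigma$.
Then
\[
W_{\bar\sigma}\simeq W_\sigma^\vee\otimes\chi\simeq W_\sigma\otimes\chi\chi_\sigma^{-1}.
\]
On a Frobenius element, $(\chi_\sigma\chi^{-1})^{2d}$ takes the value $\sigma(\beta^2/q^{2d})=\sigma(\beta/\bar\beta)$.
If $\nu$ were balanced, these values would lie in the finite group of roots of unity of $\sigma(K)$, by Lemma~\ref{lem:frobenius}(2).
Then $\chi_\sigma\chi^{-1}$ would have finite order, and $W_\sigma\simeq W_{\bar\sigma}$ on an open subgroup.
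Hence $\nu$ is not balanced.
\end{proof}

\subsection{Monodromy along a Hecke orbit}\label{ss:hecke}

In this subsection, $(A_0,\iota_0,\lambda_0)$ is an adapted polarized $D$-variety over $\F$ whose Newton datum $\nu$ is not basic.
Let $V$, $G$, and $\fg$ be attached to it as in Section~\ref{ss:prelim}.
Set $\Lambda\coloneqq T_\ell A_0$, and let $U\subset G$ be the stabilizer of $\Lambda$, a compact open subgroup.
We fix an isomorphism $\Z_\ell(1)\simeq\Z_\ell$ over $\F$.

\begin{lemma}\label{lem:bounded}
Let $H\subseteq G$ be a subgroup with $H\backslash G/U$ finite.
In a tensor construction on $V$, every vector $e$ fixed by $H$ is annihilated by $\fg$.
\end{lemma}

\begin{proof}
The orbit $Ge$ is a finite union of $U$-orbits, so it is bounded.
For nilpotent $X\in\fg$, the map $t\mapsto\exp(tX)e$ on $\Q_\ell$ is polynomial and bounded, hence constant.
Thus $Xe=0$.
The span of the nilpotent elements of $\fg_\sigma$ is stable under $G$, so it is an ideal.
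It is nonzero and $\fg_\sigma$ is simple, so it is all of $\fg_\sigma$.
\end{proof}

Choose a $*$-stable order $\mathcal O\subset D$ acting on $A_0$, and a full level structure $\eta_0$ of some level at least $3$ and prime to $p\ell$.
Consider the moduli problem over $\F$ of tuples $(A,\iota,\lambda,\eta)$, where $A$ is an abelian scheme of dimension $\dim A_0$, $\iota$ is an $\mathcal O$-action, $\lambda$ is a compatible polarization of degree $\deg\lambda_0$, and $\eta$ is a level structure.
It is represented by a scheme of finite type, finite over the moduli scheme of triples $(A,\lambda,\eta)$; compare \cite[Section~5]{Kot92}.
We impose no condition on the Lie algebra of $A$.
Let $\cM$ be the union of the connected components on which $T_\ell A$, with its $\mathcal O$-action and pairing, is isomorphic to $\Lambda$.

The group $G$ acts on the right on pairs $(y,\alpha)$, where $y$ is a geometric point of $\cM$ and $\alpha\colon\Lambda\to T_\ell A_y$ is such an isomorphism.
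Indeed, for $\gamma\in G$ the lattice $\alpha(\gamma\Lambda)$ defines a point $y'$ with an $\ell$-power quasi-isogeny to $y$, and we set $(y,\alpha)\gamma\coloneqq(y',\alpha\gamma)$.
At finite level this gives a correspondence $\operatorname{pr}_1,\operatorname{pr}_2\colon\cM_\gamma\to\cM$ with both maps finite \'etale, where $\cM_\gamma$ parametrizes $\alpha$ modulo $U\cap\gamma U\gamma^{-1}$.

Let $x_0$ be the point $(A_0,\iota_0,\lambda_0,\eta_0)$, and let $\cH\subseteq\cM(\F)$ be the image of the orbit $(x_0,\mathrm{id})G$.
Let $Z$ be the reduced Zariski closure of $\cH$.
Every point of $\cH$ has Newton datum $\nu$ and $p$-divisible group isomorphic to $A_0[p^\infty]$.
The next two lemmas follow the arguments of \cite{Cha95} and \cite{Cha05} respectively.

\begin{lemma}\label{lem:infinite}
The set $\cH$ is infinite.
\end{lemma}

\begin{proof}
Set $I\coloneqq G\cap\End^0(A_0)^\times$.
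Two elements of $G/U$ with the same image in $\cH$ differ by an element of $I$.
So if $\cH$ is finite, then $I\backslash G/U$ is finite.
Let $\pi$ be the Frobenius of a model of $A_0$ over which all endomorphisms are defined.
It commutes with $I$, and hence with $\fg$ by Lemma~\ref{lem:bounded}.
It also commutes with $D$, so it is a scalar on each $V_\sigma$.
Therefore $\pi\in(K\otimes\Q_\ell)\cap\End^0(A_0)=K$.
By Lemma~\ref{lem:frobenius}(1), $\nu$ is basic, contrary to our assumption.
\end{proof}

Choose an irreducible component of $Z$ of positive dimension, and a nonempty smooth affine open subset $S$ of it.
Then $\cH\cap S$ is dense in $S$.
By (F5), we may shrink $S$ so that every fiber of the universal abelian scheme $\cA\to S$ has Newton datum $\nu$.
Let $\Omega\supset\F$ be algebraically closed of infinite transcendence degree.
Choose a pair $(y,\alpha)$ with $y\in S(\Omega)$ above the generic point.
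Let $\Gamma\subseteq U$ be the image of $\pi_1(S,y)$, and set $\fh\coloneqq\Lie\Gamma$.

\begin{lemma}\label{lem:ideal}
The Lie algebra $\fh$ is an ideal of $\fg$.
\end{lemma}

\begin{proof}
The family $\cA\to S$ descends to a finite field.
The geometric monodromy group of a pure lisse sheaf on a normal variety over a finite field has semisimple identity component \cite[Corollaire~1.3.9 and Th\'eor\`eme~3.4.1(iii)]{Del80}.
A linear Lie algebra has the same derived algebra as its algebraic hull.
Hence $\fh$ is semisimple, and in particular $\fh\subseteq\fg$.

For $\gamma\in G$, we have $\operatorname{pr}_1^{-1}(\cH)=\operatorname{pr}_2^{-1}(\cH)$.
Since both projections are finite \'etale, it follows that $\operatorname{pr}_1^{-1}(Z)=\operatorname{pr}_2^{-1}(Z)$.
The generic points of this closed set are exactly its points above generic points of $Z$, under either projection.
Thus $G$ preserves the set $\cP$ of pairs $(y',\alpha')$ with $y'\in\cM(\Omega)$ above a generic point of $Z$.

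The group $\Sigma\coloneqq\Aut(\Omega/\F)$ acts on $\cP$ and commutes with $G$.
It is transitive on the $\Omega$-points above a given point of $\cM$.
So $\Sigma\backslash\cP/U$ is the finite set of generic points of $Z$.
Let $H\subseteq G$ be the stabilizer of the class of $(y,\alpha)$ in $\Sigma\backslash\cP$.
Then $H\backslash G/U$ is finite.
An element $u\in U$ lies in $H$ exactly when some element of $\Sigma$ fixes $y$ and carries $\alpha$ to $\alpha u$.
This means that $H\cap U=\Gamma$.
Consequently $h\Gamma h^{-1}\cap\Gamma$ is open in $h\Gamma h^{-1}$ for every $h\in H$, and $H$ normalizes $\fh$.

Since $\fh$ is semisimple, the trace form of $\End(V)$ is nondegenerate on $\fh$.
The orthogonal projector of $\End(V)$ onto $\fh$ is therefore defined, and it is fixed by $H$.
By Lemma~\ref{lem:bounded}, it commutes with the adjoint action of $\fg$.
Hence $[\fg,\fh]\subseteq\fh$.
\end{proof}

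The finiteness argument in the next proof is the one behind the finite intersection of central leaves and isogeny leaves in \cite{Oor04}.

\begin{lemma}\label{lem:nonzero}
The Lie algebra $\fh$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is finite, and let $S'\to S$ be a connected finite \'etale cover on which the monodromy is trivial.
Choose a model of $S'$ and $\cA$ over a finite field such that $S'$ has a rational point, and let $A_1$ be the fiber at that point.
The arithmetic fundamental group acts on the Tate module through the Galois group of the finite field.
So the generic fiber of $\cA$ and the constant variety $A_1$ have isomorphic Tate modules as Galois modules.
By (F4), after shrinking $S'$ there is an isogeny $f\colon A_1\times S'\to\cA_{S'}$, say of degree $b$.

The $D$-action and the polarization pulled back along $f$ are constant, because homomorphisms between constant abelian varieties are constant.
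Hence the image in $\cM$ of $x\in S'(\F)$ is determined by the subgroup scheme $\ker f_x\subseteq A_1[b]$, up to the finitely many choices of level structure.

Suppose that $x$ maps to $\cH$.
The prime-to-$p$ part of $\ker f_x$ has finitely many possibilities.
Its $p$-part is the kernel of the restriction to $A_1[p^\infty][b]$ of an element of
\[
R\coloneqq\Hom(A_1[p^\infty],A_0[p^\infty]).
\]
This restriction depends only on the class in $R/bR$, which is finite because $R$ is a finitely generated $\Z_p$-module.
So only finitely many points of $\cH$ lie in the image of $S'$.
That image is a nonempty open subset of $S$, in which $\cH$ is dense.
This contradicts $\dim S>0$.
\end{proof}

\begin{proposition}\label{prop:curve}
There are a smooth connected curve $C\subseteq S$ and an embedding $\sigma\colon K\to\Q_\ell$ such that the Lie algebra of the $\ell$-adic monodromy group of $\cA_C$ contains $\fg_\sigma$.
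\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:ideal} and~\ref{lem:nonzero}, $\fh$ contains a simple factor $\fg_\sigma$.
The Frattini subgroup $\Phi$ of the compact $\ell$-adic Lie group $\Gamma$ is open \cite[Section~10.6]{Ser89}.
Let $S_\Phi\to S$ be the corresponding connected finite \'etale cover.
By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jou83}, successive general hyperplane sections give a smooth curve $C\subseteq S$ with irreducible preimage in $S_\Phi$.
Then $\pi_1(C)$ surjects onto $\Gamma/\Phi$, and hence onto $\Gamma$.
\end{proof}

\subsection{Recovery of the endomorphism algebra}

\begin{theorem}\label{thm:slopes}
Let $\nu$ be a Newton datum of rank $n$ for $D$.
There is a $D$-variety $A$ over $k$ with $\End^0(A)=D$ and $\cN(A)=\nu$ if and only if $\delta_D(\nu)=0$ and one of the conditions \textup{(1)--(4)} of Theorem~\ref{thm:intro-slopes} holds, this condition being \textup{(1)} if $k=\F$.
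\end{theorem}

\begin{proof}
Necessity follows from Lemma~\ref{lem:newton} and Proposition~\ref{prop:necessary}.
For sufficiency, recall that endomorphism algebras do not change under extension of algebraically closed fields.

In case (1), let $A$ be a $D$-variety over $\F$ given by Theorem~\ref{thm:image}.
Choose a model over a finite field over which all endomorphisms are defined.
A datum of rank one is basic, so by Lemma~\ref{lem:frobenius}(1) we may enlarge this field until the Frobenius $\pi$ lies in $K$.
The same lemma and primitivity give $\Q(\pi)=K$.
By (F4), $\End^0(A)\otimes\Q_\ell=\End_{K\otimes\Q_\ell}(V_\ell A)$.
This has dimension $d^2[K:\Q]$, so $\End^0(A)=D$.

In cases (2)--(4), Theorem~\ref{thm:image} gives an adapted polarized $D$-variety with Newton datum $\nu$.
Let $C$ and $\sigma$ be as in Proposition~\ref{prop:curve}, and let $A$ be the geometric generic fiber of $\cA_C$.
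An algebraic closure of $\F(C)$ is an algebraic closure of $\F(t)$, so it embeds in every $k\neq\F$.
It thus suffices to prove that $E\coloneqq\End^0(A)$ equals $D$.
Identify $V_\ell A$ with $V$.
Each endomorphism is defined over a finite extension of $\F(C)$, so $E$ commutes with $\fg_\sigma$.

We first show that $E$ preserves $V_\sigma$.
The Lie algebra $\fg_\sigma$ acts trivially on $V_\tau$ for $\tau\notin\{\sigma,\bar\sigma\}$.
If $K$ is totally real, then $\sigma=\bar\sigma$.
If $K$ is a CM field and $n\geq3$, then $W_\sigma$ is not isomorphic to its dual $W_{\bar\sigma}$ as a representation of $\mathfrak{sl}(W_\sigma)$.
In either case $V_\sigma$ is an isotypic component for $\fg_\sigma$, and is preserved by $E$.

This leaves case (3).
Let $e_\tau\in K\otimes\Q_\ell$ be the projector onto $V_\tau$.
If $E$ does not preserve $V_\sigma$, then $e_{\bar\sigma}(E\otimes\Q_\ell)e_\sigma$ is a nonzero subspace of
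\[
\Hom_{\fg_\sigma}(V_\sigma,V_{\bar\sigma})=\Hom(M_\sigma,M_{\bar\sigma})\otimes\Hom_{\fg_\sigma}(W_\sigma,W_{\bar\sigma}).
\]
It is stable under $D\otimes\Q_\ell$ on both sides.
The second tensor factor is a line spanned by an isomorphism.
So the subspace is the whole space, and it contains an isomorphism $V_\sigma\to V_{\bar\sigma}$.
Now extend the endomorphisms of $A$ over a finite cover of an open subset of $C$, and specialize at a closed point.
Over a sufficiently large finite field, they commute with the Frobenius of that fiber.
Its determinants on $V_\sigma$ and $V_{\bar\sigma}$ are therefore equal, that is, $\beta=\bar\beta$ in Lemma~\ref{lem:frobenius}(2).
Since this fiber has Newton datum $\nu$, the datum is balanced, which is excluded in case (3).

We obtain in all cases a homomorphism
\[
E\longrightarrow\End_{\fg_\sigma}(V_\sigma)=\End(M_\sigma).
\]
Its kernel is generated by a central idempotent $\varepsilon$.
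The module $\varepsilon V$ is free over $K\otimes\Q_\ell$ by (F1), and its $\sigma$-part is zero.
So $\varepsilon=0$ and the homomorphism is injective.
Since $K$ maps to scalars, it follows that $K$ is central in $E$.
As $E\otimes\Q_\ell$ acts faithfully on $V$, its factor $E\otimes_{K,\sigma}\Q_\ell$ acts faithfully on $V_\sigma$.
Hence $[E:K]\leq\dim\End(M_\sigma)=d^2$, and $E=D$.
\end{proof}

\section{Explicit criteria}\label{s:explicit}

By Theorem~\ref{thm:slopes}, the pair $(D,g)$ occurs over $k$ exactly when some Newton datum of rank \eqref{e:rank} satisfies the conditions of that theorem.
In particular, $n$ must be an integer satisfying \eqref{e:away}.
Also, the pairs occurring over $\F$ are those with $n=1$ which occur over any larger $k$.
For the rest of this section we therefore assume that $k\neq\F$ and that $n$ is a positive integer satisfying \eqref{e:away}.
We say that $D$ \emph{occurs in rank $n$} if some $D$-variety $A$ of rank $n$ over $k$ has $\End^0(A)=D$.

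\subsection{Specialization to a totally real center}

\begin{theorem}\label{thm:real}
If $D$ is of type \textup{(I)}, \textup{(II)}, or \textup{(III)}, then $D$ occurs in rank $n$ if and only if the corresponding condition of Theorem~\ref{thm:main} holds.
\end{theorem}

\begin{proof}
Here $a_v\in\{0,\frac12\}$.
So the slopes $0$, $\frac12$, and $1$ satisfy the integrality condition of \eqref{e:newton} whenever their multiplicities are even.

For even $n$, the obstruction vanishes by \eqref{e:vanishing}.
If $n\geq4$, take
\begin{equation}\label{e:standard}
m_v(0)=m_v(1)=2,\qquad m_v(\tfrac12)=n-4
\end{equation}
at every $v\mid p$.
This datum is not basic, so $D$ occurs.

If $n=2$, type (III) is excluded.
In types (I) and (II), we need a place $v$ with slopes $s<1-s$, and we may use the slope $\frac12$ twice at all other places.
The least $s\geq0$ with $h_vs-a_v\in\Z$ is $a_v/h_v$.
It is less than $\frac12$ exactly when $h_v>1$ or $a_v=0$.
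The latter always holds in type (I).

For odd $n$, \eqref{e:vanishing} and \eqref{e:odd} force $D\simeq D_{p,\infty}\otimes K$.
Conversely, for this algebra the obstruction vanishes, and the integrality condition reads $m_v(s)h_v(s-\frac12)\in\Z$.
If $n\geq5$, then \eqref{e:standard} is again a Newton datum which is not basic.
If $n=3$, the slopes at $v$ are $s,\frac12,1-s$ with $h_v(\frac12-s)\in\Z$.
A solution with $0\leq s<\frac12$ exists exactly when $h_v\geq2$.
If $n=1$, all slopes are $\frac12$, and this datum is primitive exactly when $K=\Q$.
\end{proof}

\subsection{Specialization to a CM center}

\begin{theorem}\label{thm:cm}
If $D$ is of type \textup{(IV)}, then $D$ occurs in rank $n$ if and only if condition \textup{(IV)} of Theorem~\ref{thm:main} holds.
\end{theorem}

\begin{proof}
The obstruction vanishes by \eqref{e:vanishing}.
For $n=1$, the stated condition is the existence of a primitive Newton datum.
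Let $n\geq2$.
The slopes can be chosen independently on each orbit $\{v,\bar v\}$ of places above $p$.
Call an orbit \emph{split} if $v\neq\bar v$.
On a split orbit, the slopes at $v$ are subject only to the first and third conditions of \eqref{e:newton}, and they determine those at $\bar v$.
Every orbit admits some choice: take the single slope $a_v/h_v$ if it is split, and $\frac12$ otherwise.

On a nonsplit orbit, $h_v$ is even and $a_v=0$.
So we may take $m_v(0)=m_v(1)=1$ and $m_v(\frac12)=n-2$, which has distinct slopes.
Every choice on a nonsplit orbit has $t_v=n/2$.

Suppose that $n\geq3$.
On a split orbit, one of the numbers $a_v\pm\frac12$ lies in $[0,1]$; call it $a'_v$.
We may take the slope $a'_v/h_v$ with multiplicity $2$ and the slope $a_v/h_v$ with multiplicity $n-2$.
Thus every orbit admits distinct slopes, and $D$ occurs.

Suppose that $n=2$.
We need distinct slopes on some orbit, and $t_v\neq1$ on some orbit.
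On a split orbit, write the slopes at $v$ as $x_1/h_v$ and $x_2/h_v$ with $x_i\in[0,h_v]$.
The allowed choices are $x_1\neq x_2$, both in $a_v+\Z$, and $x_1=x_2\in a_v+\frac12\Z$.
This has three consequences.
\begin{itemize}
\item[(i)] Every split orbit admits $t_v\neq1$, by taking $x_1=x_2\in[0,\frac12)$.
\item[(ii)] A split orbit admits distinct slopes exactly when $a_v+1\leq h_v$, that is, unless $h_v=1$ and $a_v\neq0$.
\item[(iii)] If it does, the choice $\{x_1,x_2\}=\{a_v,a_v+1\}$ also has $t_v\neq1$, unless $2a_v+1=h_v$.
This equality means that $(h_v,a_v)$ is $(1,0)$ or $(2,\frac12)$, and then there is no other choice with distinct slopes.
\end{itemize}

Let $S_1$ be the set of split orbits and $S_2$ the set of orbits admitting distinct slopes.
Every orbit lies in $S_1\cup S_2$.
The set $S_1$ is empty exactly in case (a), and $S_2$ is empty exactly in case (b).
In either case $D$ does not occur.
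Suppose that both sets are nonempty.
If there are at least two orbits, we can choose an element of $S_1$ and a different element of $S_2$, and meet the two requirements separately.
If there is only one orbit, then (iii) shows that both requirements can be met exactly when (c) fails.
\end{proof}

Theorems~\ref{thm:real} and~\ref{thm:cm} complete the proof of Theorem~\ref{thm:main}.
We close with three instances which differ from characteristic zero.
For the first, compare \cite{Oor88,OP88}.

\begin{corollary}\label{cor:examples}
Suppose that $k\neq\F$.
\begin{enumerate}
\item The algebra $D_{p,\infty}$ occurs in dimension $g$ if and only if $g\notin\{2,3\}$.
For a real quadratic field $K$, the algebra $D_{p,\infty}\otimes K$ occurs in dimension $6$ if and only if $p$ does not split in $K$.
\item Let $K$ be an imaginary quadratic field in which $p$ splits, and let $d\geq3$.
The division algebra over $K$ with invariants $\pm1/d$ above $p$ and $0$ elsewhere occurs exactly in the dimensions $d,3d,4d,5d,\dots$.
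\item A quartic CM field occurs in dimension $4$ if and only if it has a place $v\mid p$ with $v\neq\bar v$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}.
In (1), we have $n=g$ and $n=3$ respectively.
In (2), we have $n=g/d$.
The slopes $1/d$ and $1-1/d$ give the case $n=1$, and the case $n=2$ is excluded by (b).
In (3), we have $n=2$ and all $a_v$ are zero.
Then (b) is false, and so is (c), because two conjugate places exhausting those above $p$ have $h_v=2$.
Only (a) remains.
\end{proof}

\end{document}
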